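\documentclass[12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}

\newcommand{\tensor}{\otimes}
\newcommand{\iso}{\cong}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}

\newtheorem*{state}{Main Theorem}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Exponential lower bounds]{Exponential lower bounds for free
complexes and torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
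The New Intersection Theorem bounds the length of a finite free complex
with homology of finite length. Bounding its rank is the algebraic
problem behind Halperin's Toral Rank Conjecture, and in characteristic
zero the published general bounds are only linear.

This paper proves exponential bounds with no hypothesis of formality,
of exactness, or on Euler characteristics. They apply to almost free
actions of an $r$-torus in dimension $O(r)$, and to complexes over any
regular local ring whose homology has at most exponential length. In
dimension $r + o(r)$ the bound is $2^{r - o(r)}$, as the conjecture
predicts. The bounds in terms of dimension come from a
Boij-S\"oderberg theorem for differential modules, which also proves a
conjecture of Banks.
\end{abstract}

\maketitle

\begin{state}
Let $T$ be a torus of rank $r \geq 1$, and let $X$ be a non-empty finite
$T$-CW complex of dimension $n$ with finite isotropy groups.
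\begin{enumerate}
\item[(i)] With $q = \lfloor (n-r)/2 \rfloor$ and $0^0 = 1$,
\begin{equation*}
\dim H^*(X; \bQ) \geq \max \left\{ \exp\Big( \frac{r^2}{n+r} \Big), \;
2^r \Big( \frac{q}{2n} \Big)^{q/2} \right\}.
\end{equation*}

\item[(ii)] For each $\theta \geq 1$ there is a $\gamma > 1$, depending
only on $\theta$, with the following properties. A bounded complex of
finite rank free modules over a regular local ring of dimension $r$,
whose homology is non-zero and has total length at most $\theta^r$, has
total rank at least $\gamma^r$. Likewise, if
$\dim H^*(X/T; \bQ) \leq \theta^r$, then
$\dim H^*(X; \bQ) \geq \gamma^r$.
\end{enumerate}
\end{state}

Over a local ring of dimension $r$, a finite free complex with non-zero
homology of finite length has length at least $r$. This is the New
Intersection Theorem; Roberts \cite{R} completed its proof in 1987, and
Piepmeyer-Walker \cite{PW} reproved it using Adams operations. The total
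rank of such a complex was long expected to be at least $2^r$. The
topological counterpart is Halperin's 1985 conjecture \cite{Hal} that
$\dim H^*(X;\bQ) \geq 2^r$.

In 2017, Walker \cite{W} used Adams operations to obtain $2^r$ for
resolutions of modules, over regular rings of residue characteristic not
two among others. This gives Halperin's conjecture under formality
hypotheses; see Amann-Zoller \cite{AZ}. For a general complex, Walker's
argument depends on the Euler characteristic of the homology and gives
nothing when that vanishes. Indeed, Iyengar-Walker \cite{IW} found
complexes of rank less than $2^r$. In 2026, VandeBogert \cite{V} proved
the bound $2^r$ for all complexes over regular local rings of
characteristic two. In characteristic zero, the published bounds for
arbitrary complexes and actions are linear in $r$; see \cite{AP, ABI}.

In this paper, we obtain exponential bounds when the dimension of the
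space, or the length of the homology, is not too large. We do not prove
Halperin's conjecture, and we do not know how to remove these
restrictions. In place of Adams operations we use the Boij-S\"oderberg
theory of Eisenbud-Schreyer \cite{ES} and Eisenbud-Erman \cite{EE}. That
theory concerns complexes with both a homological and an internal
grading, whereas a torus action or a complex over a local ring has only
one. Sections 1 and 3 give two ways of doing without the second grading.

The closest earlier work is by Erman \cite{E}, who used pure diagrams to
bound the Betti numbers of graded modules of small regularity, and by
Zoller \cite{Z}, who applied Boij-S\"oderberg theory to modules
extracted from a torus action. Here the whole Poincar\'e polynomial of
$X$ is decomposed into pure diagrams.

\section{Differential modules, periodic complexes, and pure diagrams}

Let $k$ be a field, $S = k[x_1, \dots, x_r]$ and
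$\m = (x_1, \dots, x_r)$. A {\em degree sequence} $d$ is a sequence of
integers $0 = d_0 < d_1 < \cdots < d_r$. Set
\begin{equation*}
\pi_j(d) = \frac{d_1 \cdots d_r}{\prod_{i \neq j} |d_i - d_j|}
\qquad (0 \leq j \leq r).
\end{equation*}
Then $\pi_0(d) = 1$. The $r$-th divided difference of a polynomial $f$
of degree less than $r$ is zero; that is,
\begin{equation} \label{HK}
\sum_{j=0}^r (-1)^j \pi_j(d) f(d_j) = 0.
\end{equation}
For integers $i$ and $y$, the {\em pure diagram} of type $(i,y,d)$ is
the array with $\pi_j(d)$ in position $(i+j, y+d_j)$, for
$0 \leq j \leq r$, and zero elsewhere. We call the first coordinate of a
position its {\em row}.

Give $S$ the standard grading. The {\em Betti table} of a bounded
complex $\bG$ of finitely generated graded free $S$-modules is the array
$\beta_{i,y}(\bG) = \dim_k H_i(\bG \tensor_S k)_y$. We use the following
two results.
\begin{enumerate}
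\item[(B1)] If $\bG$ has homology of finite length, then $\beta(\bG)$ is
a non-negative rational combination of pure diagrams. This is due to
Eisenbud-Erman \cite{EE}, extending the case of resolutions \cite{ES}.

\item[(B2)] For every $d$, a positive multiple of the pure diagram of
type $(0,0,d)$ is the Betti table of the minimal resolution of a graded
module of finite length \cite{ES}.
\end{enumerate}

Now fix coprime integers $w \geq 1$ and $a$, and regrade $S$ so that the
variables have degree $w$. A {\em differential module of type $(w,a)$}
is a finitely generated graded free $S$-module $P$ with an $S$-linear
endomorphism $\partial$ of degree $a$ such that $\partial^2 = 0$. Its
{\em Betti polynomial} is the Laurent polynomial
\begin{equation*}
b_P(t) = \sum_c b_c t^c, \qquad b_c = \dim_k H(P \tensor_S k)_c.
\end{equation*}
To {\em fold} an array, send position $(i,y)$ to the monomial
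$t^{wy - ai}$ and extend linearly. The pure diagram of type $(i,y,d)$
folds to $t^{wy-ai} \Pi_d(t)$, where
\begin{equation*}
\Pi_d(t) = \sum_{j=0}^r \pi_j(d) \, t^{w d_j - aj}.
\end{equation*}

\begin{thm} \label{cone}
Let $P$ be a differential module of type $(w,a)$ whose homology is
finite dimensional. Then $b_P(t)$ is a finite sum
\begin{equation*}
b_P(t) = \sum_{c,d} \lambda_{c,d} \, t^c \, \Pi_d(t)
\end{equation*}
with $c \in \bZ$, $d$ a degree sequence, and
$\lambda_{c,d} \in \bQ_{\geq 0}$. Conversely, a positive multiple of
any such sum is the Betti polynomial of such a $P$.
\end{thm}

\begin{rem}
For $(w,a) = (1,0)$ this description of the cone of Betti numbers was
conjectured by Banks \cite{B}. Torus actions give $(w,a) = (2,1)$. The
passage from a differential module to a periodic complex is standard
\cite{ABI}. The proof below closes off a long stretch of that complex,
applies (B1), and averages.
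\end{rem}

\begin{proof}
For the converse, take a resolution as in (B2) and regard it as a
differential module, placing a generator of homological degree $j$ and
internal degree $y$ in degree $c + wy - aj$. Then take direct sums.

Now let $P$ be given. Suppose $e$ is a homogeneous element with
$\partial e \notin \m P$. Since $\partial^2 = 0$, the elements $e$ and
$\partial e$ are linearly independent modulo $\m$. They span a
contractible differential submodule with free quotient, and passing to
the quotient changes neither $H(P)$ nor $b_P$. So we may assume
$\partial P \subseteq \m P$. Then $b_c$ is the number of generators of
$P$ of degree $c$.

For $i \in \bZ$, define a module $F_i$ over the standard graded ring $S$
by
\begin{equation*}
(F_i)_y = P_{wy - ai}.
\end{equation*}
It is free of finite rank, with $b_{wy-ai}$ generators of degree $y$.
The map $\partial$ induces maps $F_i \to F_{i-1}$ of degree zero with
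image in $\m F_{i-1}$. They form a complex $\bF$, infinite in both
directions. Since $H_i(\bF)_y = H(P)_{wy-ai}$, each $H_i(\bF)$ has
finite length. Thus $\bF_\p$ is exact for every prime $\p \neq \m$.

Fix an integer $L > 2r+1$. We extend $F_{wL} \to \cdots \to F_0$ to a
bounded complex $\bG$ with homology of finite length. On the left,
splice on a finite graded free resolution of the kernel of
$F_{wL} \to F_{wL-1}$. On the right, let $C$ be the cokernel of
$F_1 \to F_0$. For $\p \neq \m$ the sequence
\begin{equation*}
0 \to C_\p \to (F_{-1})_\p \to (F_{-2})_\p \to \cdots
\end{equation*}
is exact. So $C_\p$ is an $r$-th syzygy over the regular local ring
$S_\p$, and hence is free. Choose a finite graded free resolution
$\cdots \to E_1 \to E_0$ of the dual module $C^*$, and splice on
\begin{equation*}
F_0 \to E_0^* \to E_1^* \to \cdots,
\end{equation*}
where the first map is $F_0 \to C \to C^{**} \to E_0^*$. Because $C_\p$
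is free, the resulting complex $\bG$ is exact at every $\p \neq \m$.

For $0 < i < wL$, the differentials of $\bG$ entering and leaving degree
$i$ vanish modulo $\m$. Therefore
\begin{equation*}
\beta_{i,y}(\bG) = b_{wy - ai} \qquad (0 < i < wL).
\end{equation*}
As $a$ and $w$ are coprime, any $w$ consecutive rows in this range fold
to exactly $b_P(t)$.

Use (B1) to write $\beta(\bG)$ as a non-negative combination of pure
diagrams. Let $\Sigma_L$ be the sum of those terms lying entirely in the
rows $0 < i < wL$. A pure diagram occupies $r+1$ consecutive rows, so
$\Sigma_L$ agrees with $\beta(\bG)$ in the rows $r < i < wL - r$. Hence
its fold $\sigma_L(t)$ satisfies
\begin{equation*}
(L - 2r - 1) \, b_P(t) \leq \sigma_L(t) \leq L \, b_P(t),
\end{equation*}
coefficient by coefficient. In particular $\sigma_L/L \to b_P$ as
$L \to \infty$.

If $t^c \Pi_d$ occurs in $\sigma_L$, then each of the integers
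$c + wd_j - aj$ lies in the finite support of $b_P$. This sequence of
$r+1$ integers determines $c$ and $d$, so only finitely many pairs
$(c,d)$ occur as $L$ varies. The corresponding polynomials span a
rational polyhedral cone. It is closed, and so contains $b_P$. A
rational point of such a cone is a non-negative rational combination of
its generators.
\end{proof}

To estimate pure diagrams we need to know that a polynomial with a zero
of high order at $1$ has large coefficients. Estimates of this kind are
classical; see \cite{BEK}. The following form serves for both of the
remaining sections.

\begin{lem} \label{distance}
Let $1 \leq s \leq D$ be integers. Give the real functions on
$\{0, 1, \dots, D\}$ the standard inner product, and let $\delta$ be the
characteristic function of $\{0\}$. The squared distance from $\delta$
to the polynomials of degree less than $s$ is
\begin{equation*}
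\rho(s,D) = \frac{(D!)^2}{(D+s)! \, (D-s)!},
\end{equation*}
and $\rho(s,D) \leq \exp(-s^2/(D+1))$.
\end{lem}

\begin{proof}
By \cite[\S 2.8]{Sz}, the orthogonal polynomials $Q_0, \dots, Q_D$ for
this inner product, normalized by $Q_j(0) = 1$, satisfy
\begin{equation*}
\| Q_j \|^2 = \frac{(D+j+1)! \, (D-j)!}{(2j+1) (D!)^2}.
\end{equation*}
For $j < D$ this says $\|Q_j\|^{-2} = \rho(j,D) - \rho(j+1,D)$, where
$\rho(0,D) = 1$. The squared distance is
$1 - \sum_{j<s} \|Q_j\|^{-2} = \rho(s,D)$. Finally, apply
$\log \frac{1+u}{1-u} \geq 2u$ with $u = (2j-1)/(2D+1)$ to get
\begin{equation*}
-\log \rho(s,D) = \sum_{j=1}^s \log \frac{D+j}{D+1-j}
\geq \frac{2s^2}{2D+1}. \qedhere
\end{equation*}
\end{proof}

\section{Small dimension forces large cohomology}

\begin{thm} \label{bounds}
Let $P$ be a differential module of type $(2,1)$ with finite dimensional
homology. Assume $b_P(t)$ is a polynomial of degree at most $n$ with
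non-zero constant term. Then $n \geq r$. With
$q = \lfloor (n-r)/2 \rfloor$ and $D = r+q$,
\begin{equation*}
b_P(1) \geq \frac{(D+r)^{(D+r)/2} \, q^{q/2}}{D^D} \geq
\max \left\{ \exp\Big( \frac{r^2}{n+r} \Big), \;
2^r \Big( \frac{q}{2n} \Big)^{q/2} \right\}.
\end{equation*}
Suppose also that $b_c = 0$ for $0 < c \leq \ell$, where $\ell \geq 0$
is an integer, and that $n + r \leq \mu(\ell+2)$ for some $\mu > 1$.
Then
\begin{equation*}
b_P(1) \geq
\frac12 \left( \frac{\sqrt{\mu}+1}{\sqrt{\mu}-1} \right)^{r-1}.
\end{equation*}
\end{thm}

\begin{cor} \label{torus}
Let $X$ be as in the Main Theorem.
\begin{enumerate}
\item[(i)] The Poincar\'e polynomial of $X$ is a non-negative rational
combination of the polynomials $t^c \sum_j \pi_j(d) t^{2d_j - j}$, and
part {\rm (i)} of the Main Theorem holds.

\item[(ii)] Suppose $H^i(X;\bQ) = 0$ for $0 < i \leq \ell$. Then
Halperin's conjecture holds for the action if $n + r \leq 4(\ell+2)$ and
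$r \geq 5$, or if $n + r \leq 8(\ell+2)$ and $r \geq 32$.

\item[(iii)] The bounds in part {\rm (i)} of the Main Theorem also hold
for $\dim_k H^*(\g;k)$, where $\g$ is any $n$-dimensional Lie algebra
over a field $k$ whose center has dimension $r \geq 1$.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of Corollary]
Take $S = H^*(BT;\bQ)$. The minimal Hirsch-Brown model \cite{AP} is a
differential module $P = S \tensor H^*(X;\bQ)$ of type $(2,1)$, with
$\partial P \subseteq \m P$ and $H(P) \iso H^*_T(X;\bQ)$. Thus $b_P$ is
the Poincar\'e polynomial of $X$. The isotropy groups are finite, so
$H^*_T(X;\bQ) \iso H^*(X/T;\bQ)$ is finite dimensional. Theorems
\ref{cone} and \ref{bounds} now give (i).

For (ii), the ratio $(\sqrt\mu+1)/(\sqrt\mu-1)$ equals $3$ when
$\mu = 4$ and exceeds $2.093$ when $\mu = 8$. It remains to note that
$(3/2)^4$ and $(2.093/2)^{31}$ both exceed $4$.

For (iii), let $\iota_1, \dots, \iota_r$ be the contractions with a
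basis of the center $\z$. They anticommute with one another, have square
zero, and anticommute with the Chevalley-Eilenberg differential $d_\g$.
So $P = S \tensor \Lambda \g^*$, with
$\partial = d_\g + \sum x_i \iota_i$, is a differential module of type
$(2,1)$, and $H(P \tensor_S k) = H^*(\g;k)$. Filter $P$ by polynomial
degree plus exterior degree. The filtration is finite in each degree of
$P$, and the associated graded differential is the Koszul differential
$\sum x_i\iota_i$, whose homology is $\Lambda (\g/\z)^*$. Hence $H(P)$
is finite dimensional and the theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem]
Decompose $b_P$ as in Theorem \ref{cone}. The exponents $c + 2d_j - j$
of a term are strictly increasing in $j$, and all lie in the support of
$b_P$. So only the terms with $c = 0$ contribute to the constant term,
and $\sum_d \lambda_{0,d} = b_0 \geq 1$. Consequently there is a degree
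sequence $d$ with
\begin{equation*}
b_P(1) \geq \sum_{j=0}^r \pi_j(d)
\end{equation*}
such that every $2d_j - j$ is in the support of $b_P$. In particular
$r \leq 2d_r - r \leq n$, and so $d_r \leq D$.

Set $K(t) = \sum_j (-1)^j \pi_j(d) t^{d_j}$. Then $K(0) = 1$, and $K$ is
divisible by $(1-t)^r$ by (\ref{HK}). For $m \geq 1$, view the
coefficients of $K^m$ as a function on $\{0, \dots, mD\}$. This function
has inner product $1$ with $\delta$ and is orthogonal to the polynomials
of degree less than $mr$. Lemma \ref{distance} and the Cauchy-Schwarz
inequality give
\begin{equation*}
\rho(mr, mD)^{-1/2} \leq \|K^m\|_2 \leq \|K\|_1^m \leq b_P(1)^m,
\end{equation*}
where the norms are those of the coefficient sequences. Take $m$-th
roots and let $m \to \infty$. Stirling's formula yields
\begin{equation*}
\log b_P(1) \geq I :=
\tfrac12 \big( (D+r) \log (D+r) + q \log q - 2D \log D \big),
\end{equation*}
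which is the first inequality of the theorem.

Next,
\begin{equation*}
I = \frac12 \int_0^r \log \frac{D+x}{D-x} \, dx \geq \frac{r^2}{2D}
\geq \frac{r^2}{n+r}.
\end{equation*}
If $q = 0$, then $I = r \log 2$. Otherwise put $u = q/(2D)$. Since
$D + r = 2D(1-u)$ and $(1-u)\log(1-u) \geq -u$,
\begin{align*}
I & = D \log 2 + D(1-u) \log (1-u) + \tfrac{q}{2} \log u \\
& \geq r \log 2 + \tfrac{q}{2} \, ( \log 4 - 1 + \log u ) \\
& \geq r \log 2 + \tfrac{q}{2} \log \tfrac{q}{2n};
\end{align*}
the last step uses $D \leq n$.

For the final assertion, put $\alpha = (\ell+2)/2$. The hypotheses give
$2d_1 - 1 \geq \ell+1$ and $2d_r \leq n+r \leq 2\mu\alpha$. So
$d_1, \dots, d_r$ lie in $[\alpha, \mu\alpha]$. Let $C_{r-1}$ be the
Chebyshev polynomial of degree $r-1$, and set
\begin{equation*}
f(x) = C_{r-1} \left( \frac{\mu + 1 - 2x/\alpha}{\mu - 1} \right).
\end{equation*}
Then $|f| \leq 1$ on that interval, so (\ref{HK}) gives
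\begin{equation*}
\sum_{j=1}^r \pi_j(d) \geq f(0) \geq
\frac12 \left( \frac{\sqrt{\mu}+1}{\sqrt{\mu}-1} \right)^{r-1}.
\qedhere
\end{equation*}
\end{proof}

\begin{rem}
For $c \geq 2$, every ray in Corollary \ref{torus}(i) is a limit of rays
coming from free actions. Take $k = \bQ$ and a module $M$ as in (B2).
Double its degrees and shift its generators to degree $c$. Choose
$e \geq 2$ with $x_i^e M = 0$ for all $i$. The trivial extension of
$S/(x_1^e, \dots, x_r^e)$ by $M^{\oplus m}$ is the rational cohomology
ring of a finite, simply connected, formal complex \cite{Su}. Let $X_m$
be the principal $T$-bundle over this complex whose Chern classes are
suitable positive multiples of the $x_i$. Its cohomology is the Koszul
homology of the trivial extension, so its Poincar\'e polynomial is
\begin{equation*}
(1 + t^{2e-1})^r + m \cdot \dim (M/\m M) \cdot t^c \, \Pi_d(t).
\end{equation*}
Now let $m \to \infty$.
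\end{rem}

\section{Small homology forces large rank}

Let $(A, \m, k)$ be a Noetherian local ring of dimension $r$, of any
characteristic. Write $h(-)$ for the total length of homology. Fix a
system of parameters $x_1, \dots, x_r$ with Koszul complex $K(x)$, and
set $\kappa = h(K(x))$. When $A$ is regular we take generators of $\m$,
so that $\kappa = 1$.

Call a $\bZ/2$-graded complex $\bF$ of finite rank free $A$-modules
{\em pointed} if there are chain maps $A \to \bF \to k$ whose composite
is the canonical surjection.

\begin{thm} \label{local}
Let $\bF$ be a pointed complex of total rank $N$ with
$h = h(\bF) < \infty$. Let $s$ and $m$ be integers with $1 \leq s < r$
and $m \geq r \, (2^r h)^{1/(r-s)}$. Then
\begin{equation*}
1 + m (\kappa N + 1)^2 \geq \exp \Big( \frac{s^2}{m+1} \Big).
\end{equation*}
\end{thm}

\begin{cor}
Part {\rm (ii)} of the Main Theorem holds.
\end{cor}

\begin{proof}[Proof of Corollary]
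Replace a bounded free complex by its minimal model, and shift it so
that its lowest non-zero term is $F_0$. A basis element of $F_0$,
together with the corresponding coordinate modulo $\m$, makes it
pointed. For a torus action, localize the Hirsch-Brown model $P$ at the
homogeneous maximal ideal $\m$. Since $\m P$ is zero in degree one, the
element $1 \in H^0(X;\bQ)$ is a cycle, and this complex is pointed in
the same way. In both cases $\kappa = 1$ and $h \leq \theta^r$.

Put $u = \log(2\theta)$, $s = \lfloor r/(1+u) \rfloor$ and
$m = \lceil 6\theta r \rceil$. Then $r/(r-s) \leq 1 + 1/u$, so
$(2^rh)^{1/(r-s)} \leq \exp(u+1) \leq 6\theta$. For large $r$ the
theorem applies and gives
\begin{equation*}
\log N \geq \frac{r}{12 \, \theta \, (1 + \log 2\theta)^2} - O(\log r),
\end{equation*}
with implied constant depending only on $\theta$. Also $N \geq 2$ for
every $r \geq 1$, since a $\bZ/2$-graded complex of rank one has zero
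differential. So decreasing $\gamma$ takes care of the finitely many
remaining values of $r$.
\end{proof}

\begin{proof}[Proof of Theorem]
The function $V \mapsto h(\bF \tensor_A V)$, on bounded complexes of
finite rank free modules, is homotopy invariant and subadditive on exact
triangles. Filtering $V$ by its terms, or by its cycles and boundaries,
gives
\begin{equation} \label{trivial}
h(\bF \tensor V) \leq h \cdot \rank V
\qquad \text{and} \qquad
h(\bF \tensor V) \leq N \cdot h(V).
\end{equation}

Note that $m \geq r$. Define a norm on the real polynomials $p$ of
degree less than $r$ by
\begin{equation*}
\| p \| = \kappa N \sum_{y=1}^m |p(y)| \; + \;
2^r h \sum_{y = m-r+1}^m |p(y)|.
\end{equation*}
The main step is to show that
\begin{equation} \label{master}
|p(0)| \leq \|p\|.
\end{equation}

First let $p(y) = \prod_{i=1}^{r-1} (z_i - y)$, with the $z_i$ positive
integers. We use the construction of supernatural bundles from
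\cite{ES}, carried out over $\bZ$. On $Y = (\bP^1_\bZ)^{r-1}$, set
\begin{equation*}
\cL(j) = \cO(z_1 - 1 + j, \dots, z_{r-1} - 1 + j).
\end{equation*}
By the K\"unneth formula, the cohomology of $\cL(-y)$ is free of rank
$|p(y)|$ and lies in a single degree. That degree is zero when
$y \leq 0$.

The coefficients of a product of $r-1$ binary linear forms are $r$
sections of $\cO(1, \dots, 1)$ with no common zero. They define a finite
map $Y \to \bP^{r-1}_\bZ$. Through these sections, the ring
$B = \bZ[X_1, \dots, X_r]$ acts on
\begin{equation*}
C = \bigoplus_{j \in \bZ} \check{C}(Y, \cL(j)),
\end{equation*}
the sum of the \v{C}ech complexes for the standard affine cover. This is
a bounded complex of graded $B$-modules that are free over $\bZ$. For
$y \geq 0$, the subcomplex $U_y = C_{\geq -y}$ has finitely generated
cohomology, and so is perfect over $B$. Send $X_i$ to $x_i$, and let
$V_y$ be the minimal free $A$-complex representing
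$U_y \tensor^{\mathbf L}_B A$. We estimate $h(\bF \tensor V_y)$ at
$y = 0$, at each step, and at $y = m$.

The complex $U_0$ is quasi-isomorphic to the module
$\Gamma = \bigoplus_{j \geq 0} H^0(Y, \cL(j))$, whose lowest graded
piece is $\bZ^{p(0)}$. The maps $B^{p(0)} \to \Gamma \to \bZ^{p(0)}$
induce chain maps $A^{p(0)} \to V_0 \to k^{p(0)}$ whose composite is the
canonical surjection. Tensor these with $A \to \bF \to k$. The same
surjection then factors through $\bF \tensor V_0$, and so
\begin{equation} \label{start}
h(\bF \tensor V_0) \geq p(0).
\end{equation}

The quotient $U_y/U_{y-1}$ is killed by the $X_i$, and is
quasi-isomorphic to a shift of $\bZ^{|p(y)|}$. Hence the cone of
$V_{y-1} \to V_y$ is a shift of $K(x)^{|p(y)|}$, up to homotopy. By
(\ref{trivial}),
\begin{equation} \label{step}
h(\bF \tensor V_{y-1}) \leq h(\bF \tensor V_y) + \kappa N \, |p(y)|.
\end{equation}

The rank of $V_m$ is the dimension of the homology of
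$K(X) \tensor_B U_m \tensor_\bZ k$. In internal degree $j$, this complex
is built from $\binom{r}{i}$ copies of $C_{j-i} \tensor k$ for each $i$
with $0 \leq i \leq r$ and $j - i \geq -m$. It is zero for $j < -m$. For
$j \geq r - m$ every $i$ occurs, and it is acyclic because the Koszul
complex on our $r$ sections is exact on $Y_k$. In the remaining degrees
only the complexes $C_{-y} \tensor k$ with $m - r < y \leq m$ occur,
each at most $2^r$ times in all. Thus (\ref{trivial}) gives
\begin{equation} \label{finish}
h(\bF \tensor V_m) \leq 2^r h \sum_{y = m-r+1}^m |p(y)|.
\end{equation}
Together, (\ref{start}), (\ref{step}) and (\ref{finish}) prove
(\ref{master}) for this $p$.

In general, it suffices to check (\ref{master}) at the extreme points
$p$ of the unit ball of $\|\cdot\|$. Suppose such a $p$ has fewer than
$r-1$ distinct zeros in $\{1, \dots, m\}$. Then some $g$ of degree less
than $r$, not proportional to $p$, vanishes at all of them. On the plane
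spanned by $p$ and $g$, the norm is a linear function near $p$. This
contradicts extremality. So $p$ is a scalar multiple of one of the
polynomials already treated, and (\ref{master}) is proved.

Finally, use Lemma \ref{distance} with $D = m$. Let $Q$ be the
orthogonal projection of $\delta$ onto the polynomials of degree less
than $s$, and put $\rho = \rho(s,m) < 1$. Then
$Q(0) = \sum_{y=0}^m Q(y)^2 = 1 - \rho$, so
$\sum_{y=1}^m Q(y)^2 = \rho(1-\rho)$. Take
\begin{equation*}
p(y) = Q(y) \, (1 - y/m)^{r-s},
\end{equation*}
which has degree less than $r$. The second factor lies between $0$ and
$1$ on $[0,m]$. For $m - r < y \leq m$ it is at most
$(r/m)^{r-s} \leq (2^r h)^{-1}$. Hence (\ref{master}) gives
\begin{equation*}
1 - \rho \leq (\kappa N + 1) \sum_{y=1}^m |Q(y)|
\leq (\kappa N + 1) \sqrt{m \rho (1-\rho)}.
\end{equation*}
This says $\rho^{-1} \leq 1 + m(\kappa N + 1)^2$, and the estimate for
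$\rho$ in Lemma \ref{distance} finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP}
C.~Allday and V.~Puppe.
{\em Cohomological methods in transformation groups}.
Cambridge University Press, 1993.

\bibitem{AZ}
M.~Amann and L.~Zoller.
The toral rank conjecture and variants of equivariant formality.
{\em J. Math. Pures Appl.}, 173, 2023.

\bibitem{ABI}
L.~L. Avramov, R.-O. Buchweitz, and S.~Iyengar.
Class and rank of differential modules.
{\em Invent. Math.}, 169:1--35, 2007.

\bibitem{B}
M.~Banks.
Boij-S\"oderberg conjectures for differential modules.
Preprint, 2022.

\bibitem{BEK}
P.~Borwein, T.~Erd\'elyi, and G.~K\'os.
Littlewood-type problems on $[0,1]$.
{\em Proc. London Math. Soc.}, 79:22--46, 1999.

\bibitem{EE}
D.~Eisenbud and D.~Erman.
Categorified duality in Boij-S\"oderberg theory and invariants of free
complexes.
{\em J. Eur. Math. Soc.}, 19:2657--2695, 2017.

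\bibitem{ES}
D.~Eisenbud and F.-O. Schreyer.
Betti numbers of graded modules and cohomology of vector bundles.
{\em J. Amer. Math. Soc.}, 22:859--888, 2009.

\bibitem{E}
D.~Erman.
A special case of the Buchsbaum-Eisenbud-Horrocks rank conjecture.
{\em Math. Res. Lett.}, 17:1079--1089, 2010.

\bibitem{Hal}
S.~Halperin.
Rational homotopy and torus actions.
In {\em Aspects of topology}, London Math. Soc. Lecture Note Ser. 93,
pages 293--306. Cambridge University Press, 1985.

\bibitem{IW}
S.~B. Iyengar and M.~E. Walker.
Examples of finite free complexes of small rank and small homology.
{\em Acta Math.}, 221:143--158, 2018.

\bibitem{PW}
G.~Piepmeyer and M.~E. Walker.
A new proof of the New Intersection Theorem.
arXiv preprint, 2007.

\bibitem{R}
P.~Roberts.
Le th\'eor\`eme d'intersection.
{\em C. R. Acad. Sci. Paris S\'er. I Math.}, 304:177--180, 1987.

\bibitem{Su}
D.~Sullivan.
Infinitesimal computations in topology.
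{\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 47:269--331, 1977.

\bibitem{Sz}
G.~Szeg\H{o}.
{\em Orthogonal polynomials}.
American Mathematical Society, fourth edition, 1975.

\bibitem{V}
K.~VandeBogert.
Carlsson's conjecture and the generalized total rank conjecture in
characteristic two.
arXiv:2607.22844, 2026.

\bibitem{W}
M.~E. Walker.
Total Betti numbers of modules of finite projective dimension.
{\em Ann. of Math.}, 186:641--646, 2017.

\bibitem{Z}
L.~Zoller.
New bounds on the toral rank with application to cohomologically
symplectic spaces.
{\em Transform. Groups}, 25, 2020.

\end{thebibliography}

\end{document}
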